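\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\mainexample}{\medskip\noindent\textbf{Main example.} }

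\begin{document}

\title{Rational curves on degenerating K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A maximally degenerate family of projective K3 surfaces determines an integral affine sphere. We prove that the segments of this sphere traced out by rational curves on the generic fibre are exactly the rational segments. In particular tropical rational curves are dense, as the picture of Fukaya and Kontsevich--Soibelman suggests, and the limits of rational curves are Zariski dense in the central fibre of any Kulikov model of the family. No genericity assumption is needed. We first show that tropical rational curves are insensitive to the periods of the central fibre. We then move the periods until the generic fibre is dominated by a Kummer surface, where every rational segment is realised by a hyperelliptic curve of genus three.
\end{abstract}

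\maketitle
\tableofcontents

\section{Introduction}

\noindent When a K3 surface degenerates maximally, it collapses to a sphere with a singular integral affine structure, and its curves collapse to graphs. Rational curves become trees, balanced away from the singularities.

Trees of this kind are central to mirror symmetry. Fukaya \cite{Fu} and Kontsevich--Soibelman \cite{KS} use them to encode instanton corrections, and the latter describe their construction as cutting the sphere along the trees into infinitely small pieces \cite[\S 1.2]{KS}. This suggests that the trees are dense. Their construction does not depend on density, and we know of no proof of it. It does not follow from the local rules of scattering: for log Calabi--Yau surfaces the same rules leave open chambers untouched \cite{GHKK,Bou}.

There is a parallel question about algebraic curves. Every complex projective K3 surface contains infinitely many rational curves \cite{CGL}, and on a very general one they are dense in the Euclidean topology \cite{CL}. Neither result controls their limits in a degeneration, where they might all specialise into one fixed curve.

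In this paper we answer both questions for every maximal one-parameter degeneration of projective K3 surfaces, by determining which segments occur in tropical rational curves.

\subsection{Walls and density (\S\ref{sec:walls})}
Let $\cX\to\Delta$ be a type III Kulikov model. We call it \emph{polarised} if it carries a line bundle which is ample on the smooth fibres. Every maximally degenerate projective family has such a model after base change \cite{Ku,PP}. The dual complex $B$ of the central fibre $X_0$ is a triangulated sphere, and a curve $C$ on the geometric generic fibre has a tropicalisation $\Trop(C)\subseteq B$.

A \emph{segment} is a closed line segment of positive length in a closed triangle of $B$. It is \emph{rational} if it lies on a line through two points with rational barycentric coordinates. It is a \emph{wall} of $\cX$ if it is contained in
\[ \Trop(C_1)\cup\dots\cup\Trop(C_n) \]
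for finitely many rational curves $C_i$ on the geometric generic fibre.

\begin{mainthm}[Theorem~\ref{thm:walls}]\label{thm:A}
Let $\cX$ be a polarised type III Kulikov model. A segment in $B$ is a wall if and only if it is rational.
\end{mainthm}

Thus a tropical rational curve leaves every rational point of $B$ in every rational direction. This has consequences which make no mention of tropical curves.

\begin{mainthm}[Theorem~\ref{thm:density}]\label{thm:B}
Let $\cX$ be a polarised type III Kulikov model with generic fibre $X$.
\begin{enumerate}
\item The specialisations of the rational curves on the geometric generic fibre are Zariski dense in $X_0$.
\item The closure of the union of their images in the Berkovich space $X^{\mathrm{an}}$ contains the essential skeleton.
\end{enumerate}
\end{mainthm}

\mainexample Take the pencil $x_0x_1x_2x_3+tP(x)=0$, where $P$ is a quartic with four distinct zeros on each edge of the coordinate tetrahedron and none at its vertices. A small resolution of the $24$ nodes of the total space is a polarised Kulikov model. Theorem~\ref{thm:B} says that each coordinate plane contains infinitely many curves which are components of limits of rational curves on the nearby quartics.

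\subsection{Tropical rigidity (\S\ref{sec:rigidity})}
On a K3 surface of Picard rank one we have no way of writing down the required curves. We therefore change the surface. The following result ensures that this does not move the tropical curves.

\begin{mainthm}[Theorem~\ref{thm:rigidity}]\label{thm:C}
Let $\fX\to S\times\Delta$ be a family of type III Kulikov models over a polydisc $S$. Let $\cR\subseteq\fX$ be a divisor whose fibres, away from a proper analytic subset $\Sigma$ of the base, are finite unions of rational curves. Restrict $\cR$ to a section of $S\times\Delta\to\Delta$ not contained in $\Sigma$. Up to finitely many points, the resulting tropicalisation does not depend on the section.
\end{mainthm}

Rationality enters through an integrality constraint: an edge of a tropical rational curve can only occupy a discrete set of positions.

\subsection{Moving the periods (\S\ref{sec:periods})}
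We combine Theorem~\ref{thm:C} with the regeneration theorem of Chen--Gounelas--Liedtke \cite{CGL}, which extends ideas of \cite{BHT,LL}. The outcome is that the walls do not change when we deform the periods of $X_0$ to roots of unity. The generic fibre can then be taken to have Picard rank $19$, and is dominated by the Kummer surface of the square of a Tate curve. There we construct the curves directly.

\subsection{Future directions}
Theorem~\ref{thm:A} concerns spheres arising from one-parameter degenerations, whose moduli are rational. The construction of \cite{KS} also allows irrational moduli, which we do not treat. Our walls are defined by the existence of curves, and we make no claim about their virtual counts. It would be interesting to know whether every rational segment carries a nontrivial wall-crossing function, in the sense of \cite{KS} or \cite{Lin}.

\subsection{Relation to earlier work}
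The closest result to Theorem~\ref{thm:C} is due to Alexeev--Engel \cite{AE}. For rational curves in the primitive polarisation class, they prove that the limit in a Kulikov surface does not depend on the smoothing. Their proof uses admissible stable maps, whereas ours uses Newton polyhedra and applies to every class. They also point out that the structure of the tropical rational curve divisor is unknown. Theorem~\ref{thm:A} determines the segments which occur when all degrees are taken together, though not those in a fixed degree.

For $\PP^2$ relative to a cubic, the regions with and without dense walls are studied in \cite{Bou,GR}. The use of hyperelliptic curves to produce rational curves on Kummer surfaces is classical, and is exploited in \cite{BT}. Proposition~\ref{prop:genus3} is a hyperelliptic variant of the realisation results of Nishinou \cite{Ni} for abelian surfaces. The moments in \S\ref{sec:moments} are those of the tropical Menelaus relation \cite{Mi}.

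\subsection{User's guide}
The hypotheses become stronger from one section to the next.
\begin{itemize}
\item In \S\ref{sec:rigidity} the family of Kulikov models is arbitrary. The main result is Theorem~\ref{thm:rigidity}.
\item In \S\ref{sec:periods} we add a polarisation, and reduce to Picard rank $19$ (Theorem~\ref{thm:reduction}).
\item In \S\ref{sec:walls} we assume Picard rank $19$, construct the curves (Proposition~\ref{prop:genus3}), and deduce Theorems~\ref{thm:A} and~\ref{thm:B}.
\end{itemize}

\subsection{Background and conventions}
We work with complex analytic germs and shrink the base whenever needed. A \emph{type III Kulikov model} is a proper map $\cX\to\Delta$ from a smooth threefold with trivial canonical bundle, whose fibres over $t\neq0$ are K3 surfaces and whose central fibre $X_0$ is a reduced simple normal crossings surface with algebraic components and at least one triple point. Each component is then rational, and its double curves form an anticanonical cycle of smooth rational curves. The two self-intersection numbers of a double curve add up to $-2$. See \cite[\S3]{AE} for details. We fix an orientation of $B$.

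We write $K$ for the field of convergent Laurent series in $t$, and $\Kbar$ for its algebraic closure, the field of convergent Puiseux series. The valuation is normalised by $\val t=1$. The generic fibre $X$ of a polarised model is a projective K3 surface over $K$. A \emph{rational curve} is an integral curve of geometric genus zero.

\section{Tropical rigidity of rational curves}\label{sec:rigidity}

\noindent In this section $\fX\to S\times\Delta$ is a \emph{Kulikov family} over a polydisc $S$. This means a proper map which restricts to a type III Kulikov model over each $\{s\}\times\Delta$, and which in suitable local coordinates $(x,y,z,s)$ is given by $t=x$, $t=xy$ or $t=xyz$. All the singular fibres have the same dual complex $B$.

\subsection{Tropicalising a divisor}
An \emph{arc} is a holomorphic germ $\alpha\colon(\C,0)\to S\times\Delta$ with $t\circ\alpha=\tau^k$. It is a \emph{section} if $k=1$. A \emph{point} $P$ of the pullback $\fX_\alpha$ is a lift of $\alpha$ with coordinates in $\Kbar$. The valuations at $P$ of the local equations of the components of $\{t=0\}$ add up to $1$, and are the barycentric coordinates of a point $\trop(P)\in B$.

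For an effective Cartier divisor $Z$ on $\fX_\alpha$, let $\Trop(Z)$ be the closure of $\{\trop(P):P\in Z\}$. At a triple point we expand a local equation for $Z$, writing $\tau=(xyz)^{1/k}$, as
\[ F=\sum_m c_m\,x^{m_1}y^{m_2}z^{m_3}. \]
On the corresponding triangle we define
\[ g_Z(b)=\min\{\langle m,b\rangle : c_m\neq0\}. \]
Only finitely many terms matter. The number $g_Z(b)$ is the value on $F$ of the monomial valuation with weights $b$. It is therefore independent of choices, and $g_Z$ is a continuous function on $B$.

Consider an edge of the corner locus of $g_Z$ in an open triangle. Choose a basis $\xi,\eta$ of the group of Laurent monomials in $x,y$ such that the edge lies on a line $\val\eta=c$. The affine pieces of $g_Z$ on its two sides differ by $\pm w(\val\eta-c)$ for a positive integer $w$, the \emph{weight} of the edge. The next lemma is the usual Newton polygon argument.

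\begin{lemma}\label{lem:newton}
In each open triangle, $\Trop(Z)$ is the corner locus of $g_Z$. More precisely, let $(\val\xi,\val\eta)=(r,c)$ be a rational interior point of an edge of weight $w$, and let $\kappa\in\C^*$. The number of points $P\in Z$ over this triangle with $\xi(P)=\kappa t^r$ and $\val\eta(P)=c$ is at least $1$ and at most $w$.
\end{lemma}

\begin{proof}
If the minimum defining $g_Z(\trop P)$ is attained only once, then $F(P)\ne0$. For the second statement, substitute $\xi=\kappa t^r$ and $\eta=t^c\eta'$ in $F$ and divide by $t^{g_Z(r,c)}$. The result is holomorphic in $\eta'$ and a root of $t$, near $\C^*\times\{0\}$. At $t=0$ it is a Laurent polynomial with $w$ roots in $\C^*$, counted with multiplicity. Weierstrass preparation gives the claim.
\end{proof}

\begin{lemma}\label{lem:determined}
Let $\alpha$ be a section. Up to finitely many points, $\Trop(Z)$ is determined by the function $g_Z$ modulo constants and the degrees $Z\cdot D$ on the double curves.
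\end{lemma}

\begin{proof}
By Lemma~\ref{lem:newton} it remains to treat an open edge of $B$. Let $D\subseteq V_1\cap V_2$ be the corresponding double curve and put $n_i=V_i\cdot D$, so that $n_1+n_2=-2$. For all but finitely many $b$ on the edge, the equation of $Z$ along $D$ has a single leading term for the weights $b$. If it has order $i$ along $V_1$ and $j$ along $V_2$, it is a nonzero section of $\OO(Z-iV_1-jV_2)|_D$.

For rational $b$, substitute $x=t^{b_1}$ and $y=t^{b_2}$ and argue as before. We find that $Z$ has a point over $b$ if and only if this section vanishes somewhere away from the two triple points of $D$. Let $(i,j,k_3)$ and $(i,j,k_4)$ be the exponents which give $g_Z$ near $b$ on the two adjacent triangles. The section vanishes to orders $k_3$ and $k_4$ at the triple points, so the number of its other zeros is
\[ Z\cdot D-in_1-jn_2-k_3-k_4. \]
Adding a constant to $g_Z$ adds that constant to each of $i,j,k_3,k_4$, and does not change this number.
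\end{proof}

\subsection{Integrality of moments}\label{sec:moments}
The important feature of the following bound is that it does not involve the ramification of the arc.

\begin{proposition}\label{prop:moment}
Let $\alpha$ be any arc, and suppose that the fibres of $Z\subseteq\fX_\alpha$ over $\tau\ne0$ are finite unions of rational curves. If an edge of weight $w$ lies on the line $\val\eta=c$, then $w!\,c\in\Z$.
\end{proposition}

\begin{proof}
Increase $k$ so that semistable reduction applies to the normalised horizontal components of $Z$. These are then the images of finitely many maps $f\colon\mathcal C\to\fX$, where $\mathcal C$ is a smooth surface over the $\tau$-disc. The general fibre of $\mathcal C$ is $\PP^1$, mapped birationally onto its image, and the central fibre is a reduced nodal tree $\bigcup_vC_v$.

The components of $\{t=0\}$ pull back to divisors supported on this tree. Their multiplicities along $C_v$, divided by $k$, define a point $b_v\in B$. It is interior to the cell of the smallest stratum containing $f(C_v)$. At a node $\zeta\zeta'=\tau$ joining $C_v$ to $C_{v'}$, their local equations pull back to monomials in $\zeta,\zeta'$ times units. With $\zeta$ the coordinate on $C_v$, a point specialising to this node has tropicalisation
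\[ b_v+(\val\zeta)\,u_{vv'},\qquad u_{vv'}=k(b_{v'}-b_v), \]
and $u_{vv'}$ is an integer vector. Hence the image of $f$ tropicalises to the union of the points $b_v$ and the segments $[b_v,b_{v'}]$.

We recall the balancing condition, as in \cite{GS}. Let $V$ be a component of $\{t=0\}$ in a small neighbourhood of the smallest closed stratum containing $f(C_v)$. Since $-C_v^2$ is the valency of $v$, the $V$-coordinate of $\sum_{v'}u_{vv'}$ equals $f^*V\cdot C_v$. If $b_v$ is interior to a triangle, then $C_v$ is contracted and the sum vanishes.

Suppose that $b_v$ is interior to an edge of $B$, and use the notation $D,n_1,n_2$ of Lemma~\ref{lem:determined}. Unfold the two adjacent triangles in the plane, placing the ends of the edge at $p_1=(0,0)$ and $p_2=(1,0)$, and the opposite vertices at $p_3=(0,1)$ and $p_4=(-n_2,-1)$. Then
\[ \sum_{v'}u_{vv'}=\deg(C_v\to D)\,(n_1p_1+n_2p_2+p_3+p_4)=0. \]

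Now define the \emph{moment} of an oriented edge of the tree by
\[ \mu_{vv'}=\det(b_v,u_{vv'})\in\Q/\Z, \]
using an oriented unimodular chart on a triangle containing the segment. Two such charts differ by an element of $\mathrm{SL}_2(\Z)\ltimes\Z^2$, and a segment in an edge of $B$ has moment zero in either triangle. So $\mu_{vv'}$ is well defined, and clearly $\mu_{v'v}=-\mu_{vv'}$.

If $b_v$ is a vertex of $B$, then every $\mu_{vv'}$ vanishes. Otherwise $\sum_{v'}\mu_{vv'}=0$ by balancing. Thus $\mu$ is a $1$-cycle on a tree, with coefficients in $\Q/\Z$, and so $\mu=0$.

By Lemma~\ref{lem:newton}, some segment $[b_v,b_{v'}]$ overlaps the given edge in an interval. In the chart $(\val\xi,\val\eta)$ we have $u_{vv'}=(\pm w',0)$ with $w'>0$, and $\mu_{vv'}=0$ says that $w'c\in\Z$. At the node, $\xi$ is a unit times a power of $\tau$ times $\zeta^{\pm w'}$. For $(r,c)$ a rational point interior to the overlap, the equation $\xi=\kappa t^r$ therefore has $w'$ solutions there. For general $\kappa$ their images in $Z$ are distinct, since $f$ is birational on the general fibre. Lemma~\ref{lem:newton} gives $w'\le w$, and hence $w!\,c\in\Z$.
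\end{proof}

\subsection{Independence of the section}

\begin{theorem}\label{thm:rigidity}
Let $\cR\subseteq\fX$ be an effective divisor and $\Sigma\subsetneq S\times\Delta$ a closed analytic subset. Suppose that the fibres of $\cR$ away from $\Sigma$ are finite unions of rational curves. Then, up to finitely many points, $\Trop(\sigma^*\cR)$ is the same for all sections $\sigma$ not contained in $\Sigma$.
\end{theorem}

\begin{proof}
Expand a local equation for $\cR$ in $x,y,z$ along a triple locus, with coefficients which are functions of $s$. The exponents whose coefficients are not identically zero define a function $g_{\mathrm{gen}}$ on $B$. It is given by monomial valuations along the connected strata of $\fX$, so it does not depend on the coordinates or on a point of $S$. The degrees $\sigma^*\cR\cdot D$ do not depend on $\sigma$. By Lemma~\ref{lem:determined} it suffices to show that $g_{\sigma^*\cR}-g_{\mathrm{gen}}$ is constant. By continuity we may work on one open triangle.

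Write $\sigma(t)=(s(t),t)$, and restrict the family to the surface $s=s(t)+\epsilon s_1$ for a general vector $s_1$. This surface is not contained in $\Sigma$. The equation of $\cR$ becomes
\[ \sum_{m,j}c_{m,j}\,x^{m_1}y^{m_2}z^{m_3}\epsilon^j. \]
For $a\geq0$ put
\[ g(b,a)=\min\{\langle m,b\rangle+ja : c_{m,j}\neq0\}. \]
This is a minimum of finitely many affine functions. As $s_1$ is general, $g(\cdot,0)=g_{\mathrm{gen}}$. The equation does not vanish identically on $\epsilon=0$, so $g(\cdot,a)=g_{\sigma^*\cR}$ for large $a$.

For rational $a>0$ and very general $\kappa\in\C$, consider the arc $\epsilon=\kappa t^a$. It is not contained in $\Sigma$, and the substitution causes no cancellation. The pullback of $\cR$ along it therefore has tropical function $g(\cdot,a)$, and satisfies Proposition~\ref{prop:moment}.

Suppose that two maximal domains of linearity of $g$, with exponents $(m,j)$ and $(m',j')$, share a two-dimensional face. We claim that either $j=j'$ or $m-m'\in\Z(1,1,1)$. If neither holds, then for $a$ in an open interval the face cuts out an edge of the corner locus of $g(\cdot,a)$. Its weight $w$ is constant, and it lies on $\val\eta=c(a)$ where $c$ is a nonconstant affine function. It is impossible that $w!\,c(a)\in\Z$ for all rational $a$ in an interval. This proves the claim.

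It follows that the mixed derivatives $\partial_a\partial_bg$ vanish as distributions. Hence $g(b,a)-g(b,0)$ depends only on $a$, and we conclude by taking $a$ large.
\end{proof}

\section{Deforming the periods}\label{sec:periods}

\noindent We now consider polarised models. The aim is to replace a given model by one of large Picard rank with the same walls.

\subsection{Periods of Kulikov surfaces}
Let $X_0=\bigcup V_i$ be the central fibre of a type III Kulikov model, or a locally trivial deformation of one. Let $\widetilde\Lambda\subseteq\bigoplus\operatorname{Pic}V_i$ consist of the classes whose degrees agree on the double curves. The obstruction to gluing such a class to a line bundle on $X_0$ is a homomorphism $\psi\colon\widetilde\Lambda\to\C^*$, the \emph{period point}.

The surface is \emph{$d$-semistable} if and only if $\psi$ is trivial on the classes $\xi_i$ which in a smoothing are the restrictions of $\OO(V_i)$. In this case $\psi$ descends to $\Lambda=\widetilde\Lambda/\langle\xi_i\rangle$, a lattice of rank $19$. We use the following results of Friedman \cite[\S5]{Fr} and Friedman--Scattone \cite[\S\S3--5]{FS}; see also \cite[\S\S3--4]{AE}.

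\begin{theorem}[Friedman, Friedman--Scattone]\label{thm:FS}
Let $X_0$ be $d$-semistable.
\begin{enumerate}
\item The smoothing component of the versal deformation of $X_0$ is a Kulikov family $\fX\to S\times\Delta$ with $\dim S=19$. Every small $d$-semistable locally trivial deformation of $X_0$ occurs over $S\times\{0\}$. Every Kulikov model with central fibre $X_0$ is the pullback of $\fX$ along a section, after a change of the coordinate $t$.
\item Let $N$ be the logarithm of monodromy on $H^2(X_t,\Z)$, and $\delta$ a primitive vector spanning the image of $N^2$ over $\Q$. Then $H^2(X_0,\Z)$ surjects onto $\ker N$, and $\ker N/\Z\delta\cong\Lambda$.
\item Normalise the holomorphic $2$-form by $\langle\omega,\delta\rangle=1$. The functions $\exp(2\pi i\langle\omega,\gamma\rangle)$, for $\gamma\in\ker N$, extend to a holomorphic map $S\times\Delta\to\Hom(\Lambda,\C^*)$. On $t=0$ this map is the period point, and is a local isomorphism.
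\end{enumerate}
\end{theorem}

We choose coordinates so that $S$ is open in $\Hom(\Lambda,\C^*)$ and the map in (3) is the projection.

Fix $\ell\in\Lambda$ with $\ell^2>0$ and $\psi(\ell)=1$. Let $S_\ell\subseteq S$ be the smooth hypersurface germ $s(\ell)=1$, and let $\pi\colon\fX_\ell\to T$ be the restriction of $\fX$ to $T=S_\ell\times\Delta$. One lift of $\ell$ to $\ker N$ has period zero on $T$. Lift it further to $H^2(X_0,\Z)=H^2(\fX_\ell,\Z)$. Its image in the line bundle $R^2\pi_*\OO$ vanishes for $t\ne0$, and hence everywhere. So it is the class of a line bundle $\cL$ on $\fX_\ell$.

The monodromy acts on the Picard lattice of a very general fibre over $T$ through a finite group, so this lattice lies in $\ker N$. By (3) it has rank one. After replacing $\ell$ by $-\ell$ if necessary, $\cL$ is therefore ample on a very general fibre.

Let $\Sigma\subsetneq T$ be the set of points where $t=0$ or $\cL$ is not ample. This set is analytic. Indeed, on a K3 surface the cube of an ample bundle is very ample and has no higher cohomology. So away from $t=0$, the set $\Sigma$ is the locus where generators of $\pi_*\cL^{3}$ fail to separate some length two subscheme of the fibre. That locus is the image of an analytic set under a proper map to $T$.

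We say that a polarised Kulikov model has \emph{type} $(X_0,\ell)$ if its central fibre is $X_0$ and its polarisation has class $\pm\ell$. These models are precisely the pullbacks of $\fX_\ell$ along the sections through $(\psi,0)$ which are not contained in $\Sigma$.

\subsection{Divisors of rational curves}
The generators of $\pi_*\cL^3$ map $\fX_\ell$ bimeromorphically onto an analytic set $\mathfrak Y\subseteq\PP^n\times T$, and isomorphically away from $\Sigma$. Let $\mathfrak Y_d\subseteq\mathfrak Y$ be the union of the images of the nonconstant genus zero stable maps of degree at most $d$ to the fibres. It is analytic, since spaces of pointed stable maps to $\PP^n$ are proper.

Let $\cR_d\subseteq\fX_\ell$ be the strict transform of the union of those components of $\mathfrak Y_d$ which are divisors and dominate $T$. K3 surfaces are not uniruled, so the fibres of $\cR_d$ away from $\Sigma$ are finite unions of rational curves. The next result shows that no rational curve is lost by discarding the other components.

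\begin{theorem}[{Regeneration \cite[Theorem~B]{CGL}}]\label{thm:regeneration}
Consider a smooth projective family of K3 surfaces over $\C[[\epsilon]]$. Every rational curve in the special fibre is contained in the specialisation of a rational curve on the geometric generic fibre.
\end{theorem}

\begin{lemma}\label{lem:allcurves}
Every rational curve in a fibre over $T\setminus\Sigma$ lies in some $\cR_d$.
\end{lemma}

\begin{proof}
For each $d$, the discarded components of $\mathfrak Y_d$ have positive-dimensional fibres only over a proper analytic subset of $T$. Through the given point of $T$, choose a small disc contained in none of these countably many subsets. Every rational curve on the geometric generic fibre over this disc lies in some $\cR_d$, and so does its specialisation. Now apply Theorem~\ref{thm:regeneration}.
\end{proof}

\begin{corollary}\label{cor:local}
The pullbacks of $\fX_\ell$ along the sections of $T\to\Delta$ not contained in $\Sigma$ all have the same walls.
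\end{corollary}

\begin{proof}
Let $\sigma$ be such a section. A rational curve on its geometric generic fibre spreads out to a one-parameter family of rational curves. By Lemma~\ref{lem:allcurves} uncountably many of them lie in one $\cR_d$, and then all of them do. Conversely, the horizontal components of $\sigma^*\cR_d$ are families of rational curves. So a segment is a wall if and only if it lies in $\Trop(\sigma^*\cR_d)$ for some $d$. These sets are closed, and Theorem~\ref{thm:rigidity} applies.
\end{proof}

In particular all models of type $(X_0,\ell)$ have the same set of walls, which we denote by $\mathcal W(X_0,\ell)$.

\subsection{Reduction to large Picard rank}

\begin{theorem}\label{thm:reduction}
For every polarised type III Kulikov model there is another one, with the same dual complex and the same walls, whose generic fibre has Picard rank at least $19$.
\end{theorem}

\begin{proof}
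Let the given model have type $(X_0,\ell)$. After some blow-ups at corners of its boundary, each component of $X_0$ is obtained from a toric surface by an ordered sequence of blow-ups at smooth boundary points \cite[Proposition~1.3]{GHK}. The toric coordinates of these points, together with the constants used to glue the double curves, form a point $p$ of an algebraic torus.

Varying $p$ gives a locally trivial family of surfaces with dual complex $B$, as in \cite[\S4]{AE}. This family is defined over $\Z$. Each period $\psi_p(\gamma)$ is a unit in a Laurent polynomial ring over $\Z$, and so is a monomial in $p$ up to sign.

Consider the path $p_\theta=p\,|p|^{-\theta}$ for $0\le\theta\le1$, taken coordinatewise. The corresponding surfaces $X_0^\theta$ have period points $\psi\,|\psi|^{-\theta}$. They are all $d$-semistable, and $\ell$ has period $1$ on all of them.

For $\theta'$ near $\theta$, the surface $X_0^{\theta'}$ is a fibre over $S_\ell\times\{0\}$ in the family $\fX_\ell$ attached to $X_0^\theta$. A general section through that point gives a model of type $(X_0^{\theta'},\ell)$. By Corollary~\ref{cor:local}, $\mathcal W(X_0^\theta,\ell)$ is locally constant in $\theta$, and hence constant. We may therefore assume that $\psi$ takes values in the unit circle.

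The unitary characters form a totally real submanifold of $S_\ell$ of maximal dimension, in which the torsion characters are dense. The torsion characters are therefore contained in no proper analytic subset of $S_\ell$. Choose one of them, $s$, such that $\{s\}\times\Delta$ is not contained in $\Sigma$. By Corollary~\ref{cor:local}, this section gives a polarised model with the required walls.

Along this section the periods of $\ker N$ are constant and rational. Since $\ker N$ has rank $20$, they vanish on a sublattice of rank $19$. As in the construction of $\cL$, its elements are classes of line bundles on the model.
\end{proof}

\mainexample For the tetrahedron, the periods are monomials in the coordinates of the $24$ zeros of $P$ on the edges, up to sign. The proof moves these points radially to the unit circle and then makes a small perturbation.

\section{Hyperelliptic curves and walls}\label{sec:walls}

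\noindent Until \S\ref{sec:proofs} we assume that $\cX$ is a polarised type III Kulikov model whose generic fibre $X$ has Picard rank at least $19$.

\subsection{The Kummer cover}

\begin{lemma}\label{lem:kummer}
There is a Tate curve $E=\mathbb G_m/q^\Z$ over $\Kbar$, with $\nu=\val q>0$, and a dominant rational map
\[ \varphi\colon A=E\times E\dashrightarrow X_{\Kbar} \]
such that $\varphi\circ(-1)=\varphi$.
\end{lemma}

\begin{proof}
By Morrison \cite[Corollary~6.4]{Mo}, a complex projective K3 surface of Picard rank at least $19$ has a Shioda--Inose structure. By Ma \cite[Theorem~2.5]{Ma}, it is then dominated by the Kummer surface of the associated abelian surface $A'$, which has Picard rank at least $3$. These results apply over $\Kbar$, which is abstractly isomorphic to $\C$.

The transcendental cohomology of $X$ embeds in $H^2(A')$ and has infinite monodromy. So $A'$ does not have potentially good reduction. Then $\operatorname{End}(A')\otimes\Q$ acts on the rational character group of the toric part of its semistable reduction, which has dimension $1$ or $2$. Hence it is not a quaternion division algebra. By the classification of abelian surfaces of Picard rank at least $3$, the surface $A'$ is isogenous to $E\times E$, and $E$ must be a Tate curve. Compose with the isogeny.
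\end{proof}

\subsection{Comparing tropicalisations}
We have $A(\Kbar)=(\Kbar^*)^2/q^{\Z^2}$, and the valuation maps this group to $\R^2/\nu\Z^2$. The map $\varphi$ does not commute with tropicalisation at every point, but the exceptions are easy to describe.

Let $I\subseteq\R^2$ be a segment with rational endpoints, and fix a primitive $m\in\Z^2$ orthogonal to its direction. The \emph{phase} of $P\in(\Kbar^*)^2$ is the leading coefficient of the Puiseux series $P^m=P_1^{m_1}P_2^{m_2}$.

\begin{proposition}\label{prop:compare}
There is a continuous map $\Phi\colon\R^2/\nu\Z^2\to B$ with the following properties.
\begin{enumerate}
\item The torus has a finite subdivision into rational polygons, each of which is sent into a triangle of $B$ by an affine map with rational coefficients.
\item For each $I$ as above there are finite sets $I_0\subseteq I$ and $\Xi\subseteq\C^*$ such that, if $\val P\in I\setminus I_0$ and the phase of $P$ is not in $\Xi$, then $\varphi$ is defined at $P$ and
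\[ \trop\varphi(P)=\Phi(\val P). \]
\item $\Phi$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
For a closed stratum $Y\subseteq X_0$ and a point $Q$ of $X$, let $h_Y(Q)$ be the valuation at $Q$ of the ideal of $Y$. It depends only on $\trop(Q)$. On the open star of the cell of $Y$ it is the least of the barycentric coordinates belonging to that cell, and elsewhere it is zero. So $h=(h_Y)$ is a piecewise-linear embedding of $B$ in a real vector space.

Choose a projective model dominating $\cX$ on which these ideals are invertible. Write each of them as a difference of relatively very ample divisors, and choose generating sections. We obtain finitely many nonzero rational functions $f_{Y,i}$ and $f'_{Y,j}$ such that
\begin{equation}\label{eq:model}
h_Y=\min_i\val f_{Y,i}-\min_j\val f'_{Y,j}
\end{equation}
on a dense open subset $X^\circ\subseteq X$.

Write the pullback of each of these functions to $A$ as a quotient of two theta series. Add to the list a nonzero theta series vanishing wherever $\varphi$ is undefined or does not land in $X^\circ$. A theta series $\vartheta=\sum c_nP^n$ is an everywhere convergent Laurent series over the completion of $\Kbar$. Its Gauss valuation
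\[ v_a(\vartheta)=\min_n\big(\val c_n+\langle n,a\rangle\big) \]
is locally a finite minimum of rational affine functions of $a\in\R^2$. If $\val P=a$, then $\val\vartheta(P)=v_a(\vartheta)$ unless the minimal terms cancel.

Replace $\val$ by $v_a$ in \eqref{eq:model}. The result is continuous, periodic and piecewise affine in $a$. For rational $a$ it equals $h(\trop\varphi(P))$ for any $P$ over $a$ with general leading coefficients. So it always lies in $h(B)$, and defines a map $\Phi$ satisfying (1).

At all but finitely many points of $I$, the minimising exponents of each theta series differ by multiples of $m$. The minimal terms then cancel only if the phase is a root of one of finitely many nonzero polynomials. This proves (2).

For (3) we use the weight function of \cite{KS,MN}. Choose a finite extension $K'/K$ over which $E$ is a split Tate curve and $\varphi$ is defined. Let $\omega$ generate the relative canonical bundle of $\cX$. The weight of a divisorial valuation of $K(X)$ lying over $t=0$ is
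\[ \frac{1+\ord(\omega\wedge dt/t)}{\ord(t)}. \]
Define the weight on $K'(A)$ in the same way, using $\varphi^*\omega$. In characteristic zero, the ramification formula shows that a divisorial valuation of $K'(A)$ has the same weight as its restriction to $K(X)$.

On $X$ the weight is nonnegative, and it vanishes at the monomial valuation attached to any rational point $b\in B$. Any extension of this valuation to $K'(A)$ therefore has minimal weight. Now $\varphi^*\omega$ is a constant multiple of the invariant $2$-form. The fibre square of the minimal regular model of $E$ is toroidal, with reduced central fibre and trivial relative dualising sheaf. So the divisorial valuations of minimal weight on $A$ are the toroidal ones, which are the $v_a$ with $a$ rational. Thus $b=\Phi(a)$ for some $a$. The image of $\Phi$ is compact and dense, so it is all of $B$.
\end{proof}

\subsection{Curves of genus three}
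We now realise an arbitrary rational segment on $A$ by a hyperelliptic curve, with enough freedom in the phase to apply Proposition~\ref{prop:compare}.

\begin{proposition}\label{prop:genus3}
Let $I=[a,a']\subseteq\R^2$ have distinct rational endpoints, and let $\Xi\subseteq\C^*$ be finite. There is a curve $C$ of genus three over $\Kbar$, with hyperelliptic involution $\iota$, and a morphism $f\colon C\to A$ such that:
\begin{enumerate}
\item $f\circ\iota=-f$;
\item every rational interior point of $I$ is the valuation of some $P\in(\Kbar^*)^2$ which represents a point of $f(C)$ and whose phase is not in $\Xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $u\in\Z^2$ and a scalar $w$, we write $w^u$ for the point $(w^{u_1},w^{u_2})$ of the two-dimensional torus.

\smallskip\noindent\emph{Step 1: the tropical curve.}
Choose a prime $p>\#\Xi$ not dividing the denominators of $a/\nu$ and $a'/\nu$. Choose $r\in\Z^2$ with $\langle m,r\rangle=1$. For lattice points $o_1,\dots,o_4\in\nu\Z^2$ put
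\[ r_1=a-o_1,\qquad r_2=a-o_2,\qquad r_3=o_3-a',\qquad r_4=o_4-a'. \]
We require that $r_i/\nu\equiv r\pmod p$. The vectors allowed for each $r_i$ form a coset of a lattice, so their directions are dense. We may therefore also require that $r_1,r_2$ are linearly independent with $a'-a$ in the interior of their cone, and likewise for $r_3,r_4$.

\begin{center}
\begin{tikzpicture}[>=stealth]
\draw[->,shorten >=3pt] (-2,1) node[left]{\small$o_1$} -- node[above]{\small$u_1$} (0,0);
\draw[->,shorten >=3pt] (-1.6,-1) node[left]{\small$o_2$} -- node[below]{\small$u_2$} (0,0);
\draw[->,shorten >=3pt,thick,blue] (0,0) -- node[above]{\small$u_0$} (2.5,0);
\draw[->,shorten >=3pt] (2.5,0) -- node[above]{\small$u_3$} (4.2,1) node[right]{\small$o_3$};
\draw[->,shorten >=3pt] (2.5,0) -- node[below]{\small$u_4$} (4.6,-1) node[right]{\small$o_4$};
\fill (0,0) circle(2pt) node[below]{\small$a$};
\fill (2.5,0) circle(2pt) node[below]{\small$a'$};
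\fill (-2,1) circle(2pt) (-1.6,-1) circle(2pt) (4.2,1) circle(2pt) (4.6,-1) circle(2pt);
\end{tikzpicture}
\end{center}

There are then integer vectors $u_0,\dots,u_4$ and positive rational numbers $\lambda_0,\dots,\lambda_4$ with
\[ u_1+u_2=u_0=u_3+u_4,\qquad \lambda_0u_0=a'-a,\qquad \lambda_iu_i=2r_i\quad(1\le i\le4). \]
Let $\Gamma$ be the double cover of the pictured tree, branched at its leaves. It has vertices $v,\bar v,v',\bar v'$ and oriented edges
\[ e_1,e_2\colon\bar v\to v,\qquad e_0\colon v\to v',\qquad e_3,e_4\colon v'\to\bar v',\qquad \bar e_0\colon\bar v'\to\bar v. \]
Give $e_i$ the slope $u_i$ and the length $\lambda_i$, and give $\bar e_0$ the same data as $e_0$. The slopes are balanced, so they define a map
\[ \beta\colon\Z^2\to H=H_1(\Gamma,\Z),\qquad \beta(n)=\sum_e\langle n,u_e\rangle\,e. \]
It is injective since $u_1,u_2$ are independent. A basis of $H$ is
\begin{equation}\label{eq:basis}
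e_1-e_2,\qquad e_3-e_4,\qquad e_1+e_0+e_3+\bar e_0.
\end{equation}
On these cycles $\gamma$, the displacement $\sum_e\gamma_e\lambda_eu_e$ equals $2(o_2-o_1)$, $2(o_3-o_4)$ and $2(o_3-o_1)$. So it lies in $\nu\Z^2$ for every $\gamma\in H$.

\smallskip\noindent\emph{Step 2: a hyperelliptic family.}
Take three-pointed copies of $\PP^1$ for $v$ and $v'$, with local coordinates at the marked points, and identical copies for $\bar v$ and $\bar v'$. Plumb them according to $\Gamma$ by equations $x_ey_e=z_e$, where $x_e$ is the coordinate at the source of $e$. Use the parameter $z_i$ for $e_i$, and $z_0$ for $\bar e_0$.

For small nonzero $z_0,\dots,z_4$ this gives a smooth curve $C_z$ of genus three. Exchanging the identical copies gives an involution $\iota$ with eight fixed points, namely $x_{e_i}=y_{e_i}=\pm\sqrt{z_i}$ for $1\le i\le4$. So $\iota$ is hyperelliptic.

We recall the standard description of the periods of such a family \cite[Chapter~III]{Fay}. For $\gamma\in H$, let $\omega_\gamma$ be the section of the relative dualising sheaf whose integral around the neck $e$ is $2\pi i\gamma_e$. On that neck it is $\gamma_e\,dx_e/x_e$ plus the differential of a holomorphic function of $x_e,y_e,z$. Integrating along a lift of $\gamma'\in H$ gives
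\[ Q_z(\gamma,\gamma'):=\exp\int_{\gamma'}\omega_\gamma=U_{\gamma\gamma'}(z)\prod_ez_e^{\gamma_e\gamma'_e}, \]
where $U_{\gamma\gamma'}$ is holomorphic and nonzero at $z=0$. By the Riemann bilinear relations $Q_z$ is symmetric, so it is a homomorphism $\operatorname{Sym}^2H\to\C^*$.

Let $W$ be a Weierstrass point on the neck $e_1$. Define a multivalued map $\tilde f\colon C_z\to(\C^*)^2$ by
\[ \tilde f(y)^n=\exp\int_W^y\omega_{\beta(n)}\qquad(n\in\Z^2). \]
It descends to a morphism $f\colon C_z\to A$ provided that
\begin{equation}\label{eq:descent}
Q_z(\beta(n),\gamma)\in q^\Z\qquad\text{for all }n\in\Z^2,\ \gamma\in H.
\end{equation}
In that case $f\circ\iota=-f$, since $\iota$ fixes $W$ and acts by $-1$ on holomorphic $1$-forms.

\smallskip\noindent\emph{Step 3: solving the period equations.}
Let $M\subseteq\operatorname{Sym}^2H$ be generated by the products $\beta(n)\gamma$. Since $\beta(\Z^2)$ has rank $2$ and $H$ has rank $3$, the group $M$ is free of rank $5$. For $\mu\in M$ write $Q_z(\mu)=U_\mu(z)\,z^{\varepsilon(\mu)}$, where $\varepsilon\colon M\to\Z^5$ records the exponents.

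Substitute $z_i=w_i\,q^{\lambda_i/\nu}$, using a compatible system of roots of $q$. By Step~1, the resulting exponent of $q$ in $Q_z(\mu)$ is an integer. So \eqref{eq:descent} holds if
\begin{equation}\label{eq:hensel}
U_\mu(z)\,w^{\varepsilon(\mu)}=1
\end{equation}
for the five elements $\mu$ of a basis of $M$.

By \eqref{eq:basis}, the subgroup $\Theta\subseteq(\C^*)^5$ on which all the characters $w^{\varepsilon(\mu)}$ are trivial is given by
\[ w_1^{u_1}=w_2^{u_2},\qquad w_3^{u_3}=w_4^{u_4},\qquad w_1^{u_1}w_3^{u_3}w_0^{2u_0}=1. \]
It is finite, because $u_1,u_2$ are independent, $u_3,u_4$ are independent, and $u_0\ne0$. The five characters therefore define an isogeny of $(\C^*)^5$. At $t=0$ the solutions of \eqref{eq:hensel} form a coset of $\Theta$, and all are nondegenerate. By the implicit function theorem each of them extends to a solution in convergent Puiseux series. This gives a curve $C$ and a morphism $f$ over $\Kbar$ satisfying (1).

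\smallskip\noindent\emph{Step 4: the phase.}
Integrate from $W$ across the component $v$ to a point $y$ on the neck $e_0$. We obtain
\[ \tilde f(y)=G\cdot(\sqrt{z_1})^{u_1}\,x_{e_0}(y)^{u_0}, \]
where $G$ is a holomorphic $(\C^*)^2$-valued function of $\sqrt{z_1},z,x_{e_0},y_{e_0}$ near the origin. The point $P=q^{o_1/\nu}\tilde f(y)$ represents $f(y)$, and
\[ \val P=a+\big(\val x_{e_0}(y)\big)\,u_0. \]
As $\val x_{e_0}(y)$ runs over the rational numbers in $(0,\lambda_0)$, this runs over the rational interior points of $I$.

Since $\langle m,u_0\rangle=0$, the phase of $P$ does not depend on $y$. Its square is $w_1(0)^{\langle m,u_1\rangle}$ times a nonzero constant which is the same for all solutions of \eqref{eq:hensel}.

Let $\zeta$ be a $p$-th root of unity. The primitive vector in the direction of each of $u_1,\dots,u_4$ is a nonzero multiple of $r$ modulo $p$. So we can solve
\[ w_1^{u_1}=w_2^{u_2}=\zeta^r,\qquad w_3^{u_3}=w_4^{u_4}=\zeta^{-r},\qquad w_0=1. \]
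This is an element of $\Theta$ with $w_1^{\langle m,u_1\rangle}=\zeta$. The solutions of \eqref{eq:hensel} therefore produce at least $p$ different phases. One of them is not in $\Xi$, which proves (2).
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}
We now drop the assumption on the Picard rank.

\begin{theorem}\label{thm:walls}
Let $\cX$ be a polarised type III Kulikov model. A segment in $B$ is a wall if and only if it is rational.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:newton}, the tropicalisation of any curve lies in a finite union of rational segments. So every wall is rational.

For the converse, Theorem~\ref{thm:reduction} lets us assume that $X$ has Picard rank at least $19$. Let $J$ be a rational segment. By extending it we may assume that its endpoints are rational.

In Proposition~\ref{prop:compare}(1), consider the polygons on which $\Phi$ has rank two. Since $\Phi$ is surjective, the union of their images is dense. It is also closed, so it equals $B$. Hence $J$ is a finite union of segments $\Phi(I)$, where each $I$ has rational endpoints.

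For each $I$, take the set $\Xi$ from Proposition~\ref{prop:compare}(2) and then the map $f\colon C\to A$ from Proposition~\ref{prop:genus3}. The composite $\varphi\circ f$ is defined at the generic point of $C$. The tropicalisation of its image contains a dense subset of $\Phi(I)$, and hence all of $\Phi(I)$. In particular the image is a curve. Finally
\[ \varphi\circ f\circ\iota=\varphi\circ(-f)=\varphi\circ f, \]
so this curve is dominated by $C/\iota\cong\PP^1$ and is rational.
\end{proof}

\begin{theorem}\label{thm:density}
Let $\cX$ be a polarised type III Kulikov model. The specialisations of the rational curves on $X_{\Kbar}$ are Zariski dense in $X_0$. The closure of the union of their images in the analytification $X^{\mathrm{an}}$ over $\C(\!(t)\!)$ contains the essential skeleton.
\end{theorem}

\begin{proof}
Let $V$ be a component of $X_0$, given by $z=0$ at a triple point. Fix coprime positive integers $i,j$. Consider the rational segment which starts at the vertex of $V$ and satisfies $\val x:\val y=i:j$. By Theorem~\ref{thm:walls}, an initial piece of it lies in $\Trop(Z)$, where $Z\subseteq\cX$ is the closure of the image of some rational curve.

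The local equation $F$ of $Z$ is not divisible by $z$. Near the vertex, $g_Z$ is therefore computed by the monomials of $F(x,y,0)$. By Lemma~\ref{lem:newton}, the Newton polygon of $F(x,y,0)$ has a bounded edge with normal vector $(i,j)$. So $Z\cap V$ has a branch along which the orders of $x$ and $y$ are in the ratio $i:j$. Finitely many curves account for only finitely many ratios. Hence $V$ contains infinitely many components of specialisations of rational curves, which proves the first statement.

The essential skeleton is the copy of $B$ in $X^{\mathrm{an}}$ formed by the monomial valuations. Let $b$ be one of its rational points. After a base change and the standard subdivision \cite[\S3]{AE}, the point $b$ corresponds to a component $V$ of a polarised Kulikov model.

Finitely many rational functions take the same valuations at $b$ as at any point whose reduction lies in a suitable dense open subset of $V$. Every neighbourhood of $b$ therefore contains all points reducing into some dense open subset of $V$. By the first statement it meets a rational curve. Since the rational points are dense in $B$, the second statement follows.
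\end{proof}

\end{document}
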